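\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Dc}{\mathcal D}
\newcommand{\ee}{\mathfrak e}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title[Collapse of 2D attractive Fermi gases]{Collapse of 2D attractive Fermi gases\\ at the Lieb--Thirring threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

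\begin{document}

\begin{abstract}
We consider $N$ fermions with $q$ spin states in the plane, attracting each other through a short-range potential or a point interaction. For large $q$ we determine when the gas collapses, by a lower bound that is uniform in $N$ and in the range of the potential. The threshold is set by the optimal constant $K$ in the Lieb--Thirring kinetic energy inequality. Rotation does not move it, even at the critical speed. With point interactions the gas is stable of the second kind for every $q$, and its binding energy per particle in the thermodynamic limit is $\exp(4\pi q/K+o(q))$ times the two-body binding energy. This extends the Hammer--Son law from one droplet of bosons to bulk matter. The two rates agree if and only if the planar Lieb--Thirring conjecture for eigenvalue sums holds. At the critical speed and for weak attraction, the gas binds with the energy of a filled lowest Landau level.
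\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In two dimensions, a contact attraction scales like the kinetic energy, and a quantum gas collapses once the coupling passes a finite threshold. For a Bose--Einstein condensate this threshold is the optimal constant $a_*\approx 11.70$ in the Gagliardo--Nirenberg inequality
\[
\frac{a_*}{2}\int_{\R^2}|u|^4\le \int_{\R^2}|\nabla u|^2\int_{\R^2}|u|^2 .
\]
Guo and Seiringer \cite{GS} described the collapse in nonlinear Schr\"odinger (NLS) theory, and Lewin, Nam and Rougerie \cite{LNR2} included rotation. Dinh, Nguyen and Rougerie \cite{DNR} showed that the picture persists at the critical speed, where the centrifugal force cancels the trap. The same constant governs the many-body problem, for increasingly singular potentials \cite{LNR1,NR,JV} and, by a recent theorem of Frank and Seiringer \cite{FS}, for point interactions.

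These results concern a single droplet, with a coupling that decreases as particles are added. Attractive bosons at fixed coupling have no thermodynamic limit. Fermions can have one, because an orbital holds at most $q$ particles if there are $q$ spin states. In this paper we ask what replaces $a_*$ when the number of particles is unrestricted. For large $q$ the answer is twice the optimal Lieb--Thirring constant.

We study the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{j=1}^N h_{x_j}-g\sum_{1\le i<j\le N}w_\eps(x_i-x_j)
\quad\text{on}\quad \bigwedge\nolimits^{N}L^2(\R^2;\C^q),
\end{equation}
and write $E(N,q)=\inf\spec H$. The one-body operator $h$ is either $-\Delta$ or the rotating oscillator
\[
h_\Omega=(-i\nabla+\Omega x^\perp)^2+(1-\Omega^2)|x|^2,\qquad 0\le\Omega\le1 .
\]
The fixed function $w\ge0$ is radial, Lipschitz and supported in the unit disc, with $\int w=1$. We put $w_\eps=\eps^{-2}w(\cdot/\eps)$ for $0<\eps\le1$. The coupling is expressed through a parameter $a>0$ by
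\begin{equation}\label{eq:g}
\frac1g=\frac qa+\frac1{4\pi}\log\frac1\eps .
\end{equation}
For $\eps=q^{-\beta}$ this is the usual scaling $g\sim a/q$. Exponentially small $\eps$ is the Gross--Pitaevskii regime, and $\eps\to0$ at fixed $q$ gives point interactions. When $N\le q$ the Pauli principle puts no restriction on the spatial wave function, so the model contains the Bose gas.

Let $\Dc$ be the set of trace-class operators $0\le\gamma\le1$ on $L^2(\R^2)$, and let $\rho_\gamma$ denote the density of $\gamma$. For $0<\nu\le\infty$ define
\begin{equation}\label{eq:K}
K_\nu:=\inf\left\{\frac{\Tr(-\Delta\gamma)}{\int\rho_\gamma^2}:\ 0\ne\gamma\in\Dc,\ \Tr\gamma\le\nu\right\},\qquad K:=K_\infty .
\end{equation}
Then $K>0$ is the optimal Lieb--Thirring constant \cite{LT}. For integer $\nu$ one gets the finite-rank constants of Frank, Gontier and Lewin \cite{FGL}, and $K_\nu=a_*/(2\nu)$ for $\nu\le1$. Since $K_\nu$ is non-increasing and $\nu K_\nu$ is non-decreasing, $K_\nu$ is continuous on $(0,\infty]$. The Lieb--Thirring conjecture for eigenvalue sums in the plane, which is open, states that $K=a_*/2$.

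\subsection{Binding with point interactions}

Take $h=-\Delta$ and $g=4\pi/\log(1/\eps)$. Griesemer and Hofacker \cite{GH} proved that, for fixed $N$, the operators \eqref{eq:H} converge as $\eps\to0$ in the norm resolvent sense, and that the limit is the point-interaction Hamiltonian of \cite{DFT}. The ground state energies converge to its ground state energy $\ee(N,q)\le0$; see also \cite[Section~1.3]{FS}. The two-body energy $\ee_2:=\ee(2,2)$ is negative, and the ratios $\ee(N,q)/\ee_2$ are pure numbers, independent of $w$. With the coupling \eqref{eq:g}, a dilation gives
\begin{equation}\label{eq:zero-range}
\lim_{\eps\to0}E(N,q)=e^{-8\pi q/a}\,\ee(N,q).
\end{equation}
The energy is subadditive in $N$. Hence
\[
S(q):=\sup_{N\ge1}\frac{\ee(N,q)}{N\ee_2}=\lim_{N\to\infty}\frac{\ee(N,q)}{N\ee_2}
\]
is both the best constant in the stability of the second kind and the binding energy per particle of the infinite system, in units of $|\ee_2|$.

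\begin{theorem}[\textbf{Binding energy with point interactions}]\label{thm:point}\mbox{}\\
The constant $S(q)$ is finite for every $q$, and
\begin{equation}\label{eq:main}
\lim_{q\to\infty}\frac{\log S(q)}{q}=\frac{4\pi}{K}.
\end{equation}
Moreover, if $q\to\infty$ and $N/q\to\nu\in(0,\infty]$, then
\begin{equation}\label{eq:main-nu}
\frac1q\log\frac{\ee(N,q)}{N\ee_2}\longrightarrow\frac{4\pi}{K_\nu}.
\end{equation}
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item[1.] For $N=q$, \eqref{eq:main-nu} says that the binding energy of $N$ bosons is $\exp(8\pi N/a_*+o(N))$. This law was predicted by Rajeev \cite{Raj} and by Hammer and Son \cite{HS}, and proved by Frank and Seiringer \cite{FS}, whose theorem is the closest to ours. Their proof reduces to wave functions with non-negative Fourier transform and relies on a de Finetti argument from \cite{JV}. Ours uses neither.
\item[2.] Lower bounds linear in $N$ were obtained for one impurity in a Fermi gas in \cite{GL}, and recently for two species in \cite{NM}, by spin-reflection positivity. We know of no earlier such bound for $q\ge3$.
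\item[3.] The operator-valued inequality of Read and Schulz \cite{RS}, lifted to the plane as in \cite{LW}, gives $K\ge\sqrt3\,\pi$. Together with $K\le a_*/2$ this yields
\[
8.567\approx e^{8\pi/a_*}\le\lim_{q\to\infty}S(q)^{1/q}\le e^{4/\sqrt3}\approx10.07 .
\]
The semiclassical constant $2\pi$ of a uniform Fermi sea would give the smaller value $e^2\approx7.39$.
\item[4.] By \eqref{eq:main} and \eqref{eq:main-nu}, the conjecture $K=a_*/2$ holds if and only if bulk matter is bound no more strongly, up to a factor $e^{o(q)}$, than separate droplets of $q$ particles. We do not decide the conjecture.
\end{enumerate}
\end{remark}

\subsection{Collapse in the mean-field limit}

The effective model is the NLS functional for orthonormal functions \cite{GLN,FGL}. We set
\[
\Ec_a(\gamma):=\Tr(h\gamma)-\frac a2\int_{\R^2}\rho_\gamma^2,\qquad
e_a(\nu):=\frac1\nu\inf\{\Ec_a(\gamma):\gamma\in\Dc,\ \Tr\gamma=\nu\},
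\]
and $e_a(\infty):=\inf_\nu e_a(\nu)$. Here $\Ec_a(\gamma)=+\infty$ if $\Tr(h\gamma)=\infty$. By concavity, $e_a(1)$ is the NLS energy studied in \cite{DNR}. For a state $\Psi$, let $\gamma_\Psi$ be the one-body density matrix summed over spin, normalized by $\Tr\gamma_\Psi=N$.

\begin{theorem}[\textbf{Mean-field limit and collapse threshold}]\label{thm:mf}\mbox{}\\
Let $h=h_\Omega$ with $0\le\Omega\le1$, and fix $a>0$. Let $q\to\infty$, let $\eps\to0$ at an arbitrary rate, and let $N/q\to\nu\in(0,\infty]$, where $\nu=\infty$ is allowed only for $\Omega=1$. Then
\[
\lim\frac{E(N,q)}N=\begin{cases}e_a(\nu)>-\infty&\text{if }a<2K_\nu,\\ -\infty&\text{if }a>2K_\nu.\end{cases}
\]
Suppose that $\Omega<1$ and $a<2K_\nu$, and let $\Psi$ be normalized states with $\langle\Psi,H\Psi\rangle\le E(N,q)+o(N)$. Then $q^{-1}\gamma_\Psi$ is relatively compact in trace norm, and its limit points lie in the closed convex hull of the minimizers for $e_a(\nu)$.
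\end{theorem}

At the critical speed there is no trap left, and $N$ may be arbitrarily large compared with $q$. For weak attraction the limit can then be computed. Let $\Pi$ be the projection on the lowest Landau level of $h_1$, which has energy $2$ and density $1/\pi$.

\begin{corollary}[\textbf{Self-bound Landau level at the critical speed}]\label{cor:hall}\mbox{}\\
In Theorem~\ref{thm:mf} take $\Omega=1$, $\nu=\infty$ and $0<a\le1$. Then
\[
\lim\frac{E(N,q)}{N}=2-\frac a{2\pi},
\]
the energy per particle of a completely filled lowest Landau level. All normalized states with $\langle\Psi,H\Psi\rangle\le E(N,q)+o(N)$ satisfy $N^{-1}\Tr(\Pi\gamma_\Psi)\to1$.
\end{corollary}

\begin{remark}\mbox{}
\begin{enumerate}
\item[1.] The threshold $2K_\nu$ does not depend on $\Omega$. In this sense the conclusion of \cite{DNR}, that collapse prevails over centrifugal expansion, holds for any amount of matter.
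\item[2.] For $N=q$, Theorem~\ref{thm:mf} gives the NLS energy with no condition on how fast $\eps\to0$. Compare $\eps=N^{-\beta}$ with $\beta<1/2$ in \cite{DNR}, and $\eps=\exp(-N^\beta)$ with $\beta<1$ in \cite{JV}. Unlike \cite{DNR}, we keep $a$ fixed. We do not treat $a=2K_\nu$ or the blow-up profile.
\item[3.] Integer quantum Hall droplets of attractive fermions are expected on physical grounds \cite{YZ,MJR}. Corollary~\ref{cor:hall} involves no projection on the lowest Landau level. Its formula stays positive up to $a=4\pi$, whereas the gas collapses at $2K\le a_*<4\pi$.
\end{enumerate}
\end{remark}

The main work is the lower bound, and it goes as follows. If all particles outside one spin state are frozen, those in that state form a free Fermi gas among static scatterers. We add and subtract a one-body potential proportional to a histogram of the frozen particles, with cells adapted to the local density. After a random change of spin basis, neighboring particles almost always have different spins, so the $q$ histograms are nearly the same. The added term then produces a positive classical energy $\Fc$. The subtracted term and the scatterers are compared with a potential whose squared $L^2$ norm is a multiple of $\Fc$, and the two contributions combine into $\Ec_a$ by the Cauchy--Schwarz inequality. The comparison fails near very close pairs of scatterers. A weak potential with a subcritical singularity pays for these.

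Several ingredients are classical. Freezing part of the system goes back to L\'evy-Leblond \cite{LL} and to Lieb and Yau \cite{LY}, and softening the interaction at the expense of kinetic energy goes back to Dyson \cite{Dy}. Local exclusion and stopping-time decompositions are used in the spirit of \cite{DL,LS,LNP}.

\section{Energy lower bound}\label{sec:lower}

We write $h=D^2+U$ with $D=-i\nabla+\Omega x^\perp$ and $U\ge0$. The case $h=-\Delta$ is $\Omega=0$, $U=0$. The min-max values of an operator $\hh$ are $\lambda_1(\hh)\le\lambda_2(\hh)\le\dots$. We put $\Tr\hh_-=\sum_j\max\{-\lambda_j(\hh),0\}$, which is subadditive in $\hh$.

\begin{proposition}[\textbf{Uniform lower bound}]\label{prop:lower}\mbox{}\\
Given $a,M>0$ and $0<\eta<1$, there is $q_0$ with the following property. Let $q\ge q_0$, $0<\eps\le1$, and let $N\ge1$ satisfy $\lambda_{\lceil N/q\rceil}(h)\le M$. Let $A$ be self-adjoint on $L^2(\R^2)$ with $\|A\|\le M$. Then
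\begin{equation}\label{eq:lower}
H+\sum_{j=1}^NA_j\ge q\inf_{\substack{\gamma\in\Dc\\ \Tr\gamma=N/q}}\Big\{(1-\eta)\Tr(h\gamma)+\Tr(A\gamma)-(1+\eta)\frac a2\int\rho_\gamma^2\Big\}-\eta N .
\end{equation}
\end{proposition}

For $h=-\Delta$ and $h=h_1$ all min-max values are at most $2$, so $N$ is unrestricted.

\subsection{Preliminaries}

\begin{lemma}[\textbf{Lieb--Thirring inequality with rotation}]\label{lem:LT}\mbox{}\\
If $\gamma\in\Dc$ and $\Tr\gamma\le\nu$, then $\Tr((h+2)\gamma)\ge K_\nu\int\rho_\gamma^2$. Consequently, for $\delta>0$,
\begin{equation}\label{eq:LT-dual}
\Tr\big(\delta(h+2)-V\big)_-\le\frac{\|V\|_2^2}{4\delta K}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_z$ be multiplication by $\pi^{-1/2}e^{-|x-z|^2/2+i\Omega z^\perp\cdot x}$. Since $\int G_zG_z^*\,dz=1$, the operator $\tilde\gamma=\int G_z\gamma G_z^*\,dz$ belongs to $\Dc$ and has density $\rho_\gamma$. A direct computation gives
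\[
\int\|\nabla(G_zu)\|_2^2\,dz=\|Du\|_2^2+(1+\Omega^2)\|u\|_2^2 .
\]
Now apply \eqref{eq:K} to $\tilde\gamma$. The bound \eqref{eq:LT-dual} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}[\textbf{Scattering function}]\label{lem:phi}\mbox{}\\
For $r\ge\eps$, the compactly supported solution of $-\Delta\varphi_r=w_\eps-w_r$ satisfies
\[
0\le\varphi_r(x)\le\frac1{2\pi}\log_+\frac r{\max\{\eps,|x|\}},\qquad
\varphi_r(x)\ge\frac1{2\pi}\log\frac r\eps-\|w\|_\infty\quad\text{for }|x|\le\eps .
\]
\end{lemma}

\begin{proof}
The solution is radial, and $-2\pi t\varphi_r'(t)=\int_{|x|<t}(w_\eps-w_r)$. This quantity vanishes for $t\ge r$ and lies between $0$ and $\min\{1,\pi\|w\|_\infty t^2/\eps^2\}$. By scaling, $\varphi_r(0)=(2\pi)^{-1}\log(r/\eps)$. Both bounds follow by integration.
\end{proof}

We shall use $\varphi_r$ together with the identity
\begin{equation}\label{eq:gsr}
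\|D(fu)\|_2^2=\|fDu\|_2^2-\int f\,\Delta f\,|u|^2\qquad\text{for real }f\in W^{2,\infty}.
\end{equation}

\begin{lemma}[\textbf{Particles of equal spin}]\label{lem:same}\mbox{}\\
There is $C_1$, depending only on $w$, such that on antisymmetric functions of any number of variables in $\R^2$,
\[
\sum_{i<j}w_\eps(x_i-x_j)\le C_1\sum_j(h_{x_j}+2).
\]
\end{lemma}

\begin{proof}
Tile the plane with squares of side $2\eps$. On each of them, in a suitable gauge, $|Du|^2+2|u|^2\ge\frac12|\nabla u|^2$. The first $k$ Neumann eigenvalues of such a square sum to at least $ck(k-1)\eps^{-2}$. Hence $\sum_j(h_{x_j}+2)$ dominates a multiple of $\eps^{-2}$ times the number of pairs lying in a common square. Average over translations of the tiling: two points at distance at most $\eps$ share a square with probability at least $1/4$.
\end{proof}

\subsection{An adapted histogram}

In the rest of this section $m$ is a large integer, and $q$ is large depending on $m$, $a$, $w$, $M$. The positive constants $c$, $C$ depend only on $a$, $w$, $M$, while $C_m$ may also depend on $m$. None of them depends on $q$, $N$ or $\eps$. Set
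\[
p:=\frac2{1+m^{-3}}<2,\qquad \theta(r):=\Big(\frac{2q}a+\frac1{2\pi}\log\frac1r\Big)^{-1}\quad(0<r\le1).
\]
Thus $2\theta(r)$ is the coupling at length $r$, and $g=2\theta(\eps)$. The function $\theta$ is increasing and satisfies
\begin{equation}\label{eq:theta}
\theta\le\frac a{2q},\qquad \theta(r)\le\Big(1+\frac aq\log\frac r{r'}\Big)\theta(r')\quad\text{for }r'\le r .
\end{equation}
In particular $\theta(r)r^{-2}$ drops by a factor at least $2$ when $r$ is doubled.

Let $\ell_*$ be the power of $2$ in $(\eps/2m,\eps/m]$. A \emph{square} now means a half-open dyadic square $Q$ of side $\ell_Q\in[\ell_*,1]$, and $Q^*$ is the closed concentric square of side $21\ell_Q$. For a finite set $Y\subset\R^2$, call $Q$ \emph{$(Y,k)$-heavy} if $\ell_Q>\ell_*$ and $Q^*$ contains more than $k$ points of $Y$. The parent of a heavy square is heavy. The maximal squares that are not heavy partition the plane, and we call them the \emph{$(Y,k)$-cells}.

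Fix a set $X$ of $N$ points. Without further indication, heavy squares and cells refer to $(X,m)$. Let $\ell(x)$ be the side of the cell containing $x$, and put
\[
n:=\sum_{Q\text{ cell}}\frac{\#(X\cap Q)}{|Q|}\one_Q,\qquad \vartheta:=\theta\circ\ell,\qquad \Lambda:=\ell^{-2}\one_{\{\ell<1\}} .
\]
For $y\in X$ let $d_y:=\max\big\{\ell_*,\frac1{32}\min\{1,\dist(y,X\setminus\{y\})\}\big\}$. The two classical energies in the proof are
\[
\Fc:=\int\vartheta n^2,\qquad \Gc:=\sum_{y\in X}d_y^{-p}.
\]
If $y$ lies in a cell of side $t<1$, the parent is heavy, so another point is within $22\sqrt2\,t<32t$ of $y$. The same reasoning applies to subsets of $X$. Therefore
\begin{equation}\label{eq:d}
d_y\le\ell_Q\quad\text{whenever }y\in Y\cap Q,\ Y\subset X,\text{ and $Q$ is a $(Y,k)$-cell with }k\ge1 .
\end{equation}

\begin{lemma}[\textbf{Geometry of the cells}]\label{lem:cells}\mbox{}
\begin{enumerate}
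\item[(i)] If $|x-x'|\le7\ell(x)$, then $\ell(x')\ge\ell(x)/4$.
\item[(ii)] Given $x$, among the points $y\in X$ with $\ell(y)>\ell_*$, at most $m$ satisfy $|x-y|\le5\ell(y)$, and at most $C_m$ satisfy $|x-y|\le5\max\{\ell(y),\eps\}$.
\item[(iii)] We have $\int\vartheta\Lambda^2\le Cm^{-2}\Fc$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\ell(x)\ge4\ell_*$. Let $Q$ be the cell of $x$, and let $Q'\ni x'$ be the square of side $\ell(x)/4$. Then $(Q')^*\subset Q^*$, so $Q'$ is not heavy.

(ii) Among the points with $|x-y|\le5\ell(y)$, take one with the largest cell $Q$. All the others lie in $Q^*$, which contains at most $m$ points. The additional points in the second claim have $\eps/2m<\ell(y)<\eps$ and lie in $B(x,5\eps)$. They occupy at most $Cm^2$ cells, with at most $m$ points each.

(iii) A cell of side less than $1$ has a heavy parent, so
\[
\int\vartheta\Lambda^2\le16\sum_{P\text{ heavy}}\theta(\ell_P)\ell_P^{-2}.
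\]
Call a heavy square $P$ \emph{terminal} if no heavy square of side $\ell_P/2$ meets $P^*$. Starting from any heavy $P$ and repeatedly passing to such a square, we reach a terminal square within distance $C\ell_P$ of $P$. Each terminal square is reached from at most $C$ squares of each side length. As $\theta(r)r^{-2}$ decays geometrically, the above sum is at most $C$ times its restriction to terminal squares.

Let $P$ be terminal. The cells meeting $P^*$ have side at least $\ell_P/2$. They have side at most $2\ell_P$, because a larger cell $Q$ would satisfy $Q^*\supset P^*$ and be heavy. Their union $\mathcal S_P$ thus has area at most $(25\ell_P)^2$, and $\int_{\mathcal S_P}n>m$. By the Cauchy--Schwarz inequality,
\[
\int_{\mathcal S_P}\vartheta n^2\ge c\,m^2\theta(\ell_P)\ell_P^{-2}.
\]
Each cell belongs to at most $C$ of the sets $\mathcal S_P$, and (iii) follows.
\end{proof}

For a finite set $Y$, the potential that we shall add and subtract is
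\begin{equation}\label{eq:Z}
Z_Y(x):=\sum_{Q\ (Y,m-1)\text{-cell}}\theta(\ell_Q)\frac{\#(Y\cap Q)}{|Q|}\one_Q(x)+q^{-2}\max\{\ell_*,\dist(x,Y)\}^{-p},
\end{equation}
with $Z_\emptyset=0$. When the points of $X$ carry labels $\sigma_y\in\{1,\dots,q\}$, we write
\[
Y_\sigma:=\{y\in X:\sigma_y\ne\sigma\}.
\]

\begin{lemma}[\textbf{Energy gain}]\label{lem:gain}\mbox{}\\
If the labels are random, with $\mathbb P(\sigma_y=\sigma_{y'})\le2/q$ for all $y\ne y'$, then
\[
\mathbb E\sum_{y\in X}Z_{Y_{\sigma_y}}(y)\ge\Big(1-\frac Cm\Big)\Fc+\frac c{q^2}\Gc-\frac{CN}q .
\]
\end{lemma}

\begin{proof}
Let $y$ lie in the cell $Q$, and put $Y=Y_{\sigma_y}$. Since $y\notin Y$, the square $Q$ is not $(Y,m-1)$-heavy. If $Q$ has a parent $P$, fix $m$ points of $X\setminus\{y\}$ in $P^*$. When none of them has the label $\sigma_y$, the square $P$ is $(Y,m-1)$-heavy, and so $Q$ is a $(Y,m-1)$-cell. By a union bound, each other point of $X\cap Q$ contributes $\theta(\ell_Q)/|Q|$ to $Z_Y(y)$ with probability at least $1-2(m+1)/q$. The first term of \eqref{eq:Z} therefore contributes at least
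\[
\Big(1-\frac{2(m+1)}q\Big)\Big(\Fc-\int\vartheta n\ell^{-2}\Big).
\]
By Lemma~\ref{lem:cells}(iii) and the Cauchy--Schwarz inequality,
\[
\int\vartheta n\ell^{-2}\le \frac{aN}{2q}+\int\vartheta n\Lambda\le\frac{aN}{2q}+\frac Cm\Fc .
\]
Finally, a nearest neighbor of $y$ belongs to $Y$ with probability at least $1/2$. So the second term of \eqref{eq:Z} has expectation at least $q^{-2}(c\,d_y^{-p}-1)$ at $y$.
\end{proof}

\subsection{One particle among frozen scatterers}

With $C_1$ from Lemma~\ref{lem:same}, define $\kappa$ by
\[
\kappa^{-1}=\theta(\eps)^{-1}-2C_1,\qquad\text{that is,}\qquad 2\kappa=\frac{g}{1-C_1g}.
\]

\begin{lemma}[\textbf{Comparison with a soft potential}]\label{lem:one}\mbox{}\\
For every labeled set $X$ there are a function $f\in W^{2,\infty}$ with $f\ge1$ and bounded potentials $V,V_1,\dots,V_q\ge0$ such that
\begin{equation}\label{eq:Vbounds}
\|V\|_2^2\le\Big(1+\frac Cm\Big)\frac{2a}q\Fc,\qquad \sum_{\sigma=1}^q\|V_\sigma\|_2^2\le C_m\Big(\frac{\Fc}q+\frac{\Gc}{q^3}\Big),
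\end{equation}
and such that, for all $\sigma$ and all $u$ in the form domain of $h$,
\begin{gather}
\Big\langle fu,\Big(h-\kappa\sum_{y\in X}w_\eps(\cdot-y)-Z_{Y_\sigma}\Big)fu\Big\rangle\ge\Big\langle u,\Big(h-\frac Cm(h+1)-V-V_\sigma\Big)u\Big\rangle,\label{eq:one}\\
\|(f-1)u\|_2^2\le Cm^{-2}\langle u,(h+1)u\rangle.\label{eq:f-1}
\end{gather}
\end{lemma}

\begin{proof}
Write $v=|u|$. The diamagnetic inequality gives $\|\nabla v\|_2^2\le\langle u,hu\rangle$. We proceed in five steps.

\medskip\noindent{\bf Step 1. Removal of the short scale.} For $y\in X$ define
\[
r_y:=\min\{\ell(y),\,q\,d_y^{p/2}\},\qquad R_y:=\max\{r_y,\eps\},\qquad c_y:=\Big(1+\frac2m\Big)\theta(R_y).
\]
By \eqref{eq:d}, $d_y\le r_y\le\ell(y)$. There are three kinds of points. We call $y$ \emph{crowded} if $\ell(y)=\ell_*$, \emph{regular} if $r_y=\ell(y)>\ell_*$, and \emph{irregular} if $r_y<\ell(y)$. Crowded points have $R_y=\eps$, and irregular points have $r_y^{-2}=q^{-2}d_y^{-p}$. In all cases $d_y\ge(r_y/q)^{1+m^{-3}}$, whence
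\begin{equation}\label{eq:small}
\theta(r_y)\log\frac{r_y}{d_y}\le\frac{a\log q}q+2\pi m^{-3}\le7m^{-3}.
\end{equation}
Set
\[
f(x):=1+\sum_{y\in X}c_y\varphi_{R_y}(x-y),\qquad L(x):=\sum_{y\in X}\log_+\frac{d_y}{\max\{\eps,|x-y|\}} .
\]
Only points with $d_y>\eps$ contribute to $L$. Such a point is at distance at least $32d_y$ from all other points of $X$. The corresponding discs $B(y,d_y)$, which we call \emph{active}, are therefore disjoint, and $B(y,d_y)$ does not meet $B(y',\eps)$ for $y'\neq y$.

Only points with $r_y>\eps$ contribute to $f$, and at most $m$ of them do so at a given $x$, by Lemma~\ref{lem:cells}(ii). For these, Lemma~\ref{lem:phi} and \eqref{eq:small} give
\[
c_y\varphi_{R_y}(x-y)\le \frac1{m^2}+\frac{c_y}{2\pi}\log_+\frac{d_y}{\max\{\eps,|x-y|\}} .
\]
It follows that
\begin{equation}\label{eq:f}
f\le1+\frac1m+\frac aqL\quad\text{on }\R^2,\qquad f\le1+\frac1m+\frac{c_y}{2\pi}\log\frac{R_y}\eps\quad\text{on }B(y,\eps).
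\end{equation}
The definition of $\kappa$ gives
\[
c_y\Big(\frac1\kappa-\frac1{2\pi}\log\frac{R_y}\eps\Big)=\Big(1+\frac2m\Big)\big(1-2C_1\theta(R_y)\big)\ge1+\frac1m .
\]
Hence $\kappa f\le c_y$ on $B(y,\eps)$, and so
\[
-\Delta f-\kappa\sum_yw_\eps(\cdot-y)f\ge-\sum_yc_yw_{R_y}(\cdot-y).
\]
Using \eqref{eq:gsr}, $f\ge1$ and $U\ge0$, we obtain
\begin{equation}\label{eq:step1}
\Big\langle fu,\Big(h-\kappa\sum_yw_\eps(\cdot-y)\Big)fu\Big\rangle\ge\langle u,hu\rangle-\sum_yc_y\int w_{R_y}(\cdot-y)f^2v^2 .
\end{equation}

\medskip\noindent{\bf Step 2. Two local inequalities.} Let $\mathcal S$ be a cell of side $t$, or a disc $B(y,3t)$ with $y\in X$ and $t\ge d_y$. Every active disc meeting $\mathcal S$ has radius at most $4t$. For a cell this follows from \eqref{eq:d} and Lemma~\ref{lem:cells}(i). For a disc it follows from $32d_{y'}\le|y-y'|\le3t+d_{y'}$ when $y'\neq y$. Since active discs are disjoint,
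\begin{equation}\label{eq:L}
\int_{\mathcal S}L^k\le C(k)\,t^2\qquad\text{for every }k\ge1 .
\end{equation}
On a cell $Q$, the H\"older and Sobolev inequalities now give $\int_QL^2v^2\le C\int_Q(v^2+|\nabla v|^2)$. Together with \eqref{eq:f} this proves \eqref{eq:f-1}. In the same way, with $\tau:=1+m^{-3}/2$ and $W\ge0$,
\begin{equation}\label{eq:cell}
\int_QWf^2v^2\le C_m\Big(\frac1{|Q|}\int_QW^\tau\Big)^{1/\tau}\int_Q\big(v^2+\ell_Q^2|\nabla v|^2\big).
\end{equation}

The second inequality spreads out a bump. Let $y\in X$ and $d_y\le t\le T$. Let $b$ and $b'$ be probability densities supported in $B(y,3t)$ and $B(y,3T)$, and bounded by $(1+\|w\|_\infty)t^{-2}$ and $(1+\|w\|_\infty)T^{-2}$ respectively. We claim that
\begin{equation}\label{eq:spread}
\int bf^2v^2\le\Big(1+\frac Cm\Big)\int b'v^2+Cm\Big(1+\log\frac Tt\Big)\int_{B(y,3T)}|\nabla v|^2 .
\end{equation}
Let $I^2$ be the last integral, and let $\bar v(s)$ be the mean of $v$ on the circle $|x-y|=3s$. By \eqref{eq:f} and \eqref{eq:L}, $\|f\|_{L^4(b\,dx)}\le1+2/m$. The Poincar\'e--Sobolev inequality gives
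\[
\|v-\bar v(t)\|_{L^4(b\,dx)}+\|v-\bar v(T)\|_{L^2(b'dx)}\le CI .
\]
Integrating along rays gives $|\bar v(t)-\bar v(T)|\le I\sqrt{\log(T/t)}$. Consequently
\[
\|fv\|_{L^2(b\,dx)}\le\Big(1+\frac2m\Big)\|v\|_{L^2(b'dx)}+CI\sqrt{1+\log(T/t)},
\]
and \eqref{eq:spread} follows by squaring.

\medskip\noindent{\bf Step 3. The softened interaction.} We bound the last term of \eqref{eq:step1}. Put $\tilde w(x)=\max_{|z|\le2/m}w(x+z)$, so that $\int\tilde w\le1+C/m$. Let $b_y=\one_Q/|Q|$, where $Q$ is the cell of $y$; then $\sum_y\theta(\ell(y))b_y=\vartheta n$. Since $R_y\le2m\ell(y)$, \eqref{eq:theta} gives $c_y\le(1+3/m)\theta(\ell(y))$. We treat the three kinds of points separately.
\begin{itemize}
\item If $y$ is crowded, then $w_\eps(\cdot-y)\le\tilde w_\eps*b_y$, and $f\le1+1/m$ on $B(y,\eps)$ by \eqref{eq:f}.
\item If $y$ is regular, apply \eqref{eq:spread} with $t=T=R_y$, $b=w_{R_y}(\cdot-y)$ and $b'=w_\eps*b_y$. Note that $b'\le\tilde w_\eps*b_y$.
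\item If $y$ is irregular, apply \eqref{eq:spread} with $t=T=R_y$ and $b=b'=w_{R_y}(\cdot-y)$.
\end{itemize}
In the last two cases the discs $B(y,3R_y)$ overlap at most $C_m$ times, by Lemma~\ref{lem:cells}(ii). Summing over $y$ gives
\begin{equation}\label{eq:step3}
\sum_yc_y\int w_{R_y}(\cdot-y)f^2v^2\le\int\Big[\Big(1+\frac Cm\Big)\tilde w_\eps*(\vartheta n)+V'\Big]v^2+\frac{C_m}q\|\nabla v\|_2^2,
\end{equation}
where $V'=Cq^{-1}\sum_{y\text{ irregular}}w_{R_y}(\cdot-y)$. The bounded overlap also gives
\begin{equation}\label{eq:V'}
\|V'\|_2^2\le C_mq^{-2}\sum_{y\text{ irregular}}r_y^{-2}\le C_mq^{-4}\Gc .
\end{equation}

\medskip\noindent{\bf Step 4. The subtracted histogram.} Let $Y=Y_\sigma$, and let $Z'$ be the first term of \eqref{eq:Z}. A cell $Q$ is either a union of $(Y,m-1)$-cells or strictly contained in one. Let $\mathcal O_\sigma$ be the union of the cells of the second type.

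Outside $\mathcal O_\sigma$, the function $Z'$ is a sum of bumps $\theta(t)b$, one for each $y\in Y\setminus\mathcal O_\sigma$. Here $b=\one_{Q'}/|Q'|$, the square $Q'$ is the $(Y,m-1)$-cell of $y$, and $t=\ell_{Q'}$. By \eqref{eq:d}, $d_y\le t\le\ell(y)$.

If $y$ is crowded, then $b=b_y$ is supported in $B(y,\eps)$, where $f\le1+1/m$. Otherwise we use \eqref{eq:spread} with $T=\max\{t,r_y\}\le\ell(y)$. We take $b'=b_y$ for regular $y$, and $b'=w_T(\cdot-y)$ for irregular $y$. Either $T=t$ or $d_y\le t\le r_y=T$, so \eqref{eq:small} gives $\theta(t)\log(T/t)\le7m^{-3}$. The discs $B(y,3T)$ overlap at most $m$ times. The total coefficient of $\|\nabla v\|_2^2$ is therefore at most $Cm^2(q^{-1}+m^{-3})\le C/m$, and
\begin{equation}\label{eq:step4a}
\int_{\R^2\setminus\mathcal O_\sigma}Z'f^2v^2\le\int\Big[\Big(1+\frac Cm\Big)\vartheta n+V_\sigma'\Big]v^2+\frac Cm\|\nabla v\|_2^2 .
\end{equation}
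The potential $V'_\sigma$ collects the irregular points. As in \eqref{eq:V'}, $\|V'_\sigma\|_2^2\le C_mq^{-4}\Gc$.

Now let $Q\subset\mathcal O_\sigma$ be a cell. The $(Y,m-1)$-cell containing it has side greater than $\ell_Q\ge\ell_*$, and hence holds fewer than $m$ points of $Y$. So $Z'\le m\vartheta\Lambda$ on $Q$, and \eqref{eq:cell} yields
\begin{equation}\label{eq:step4b}
\int_{\mathcal O_\sigma}Z'f^2v^2\le C_m\int_{\mathcal O_\sigma}\vartheta\Lambda v^2+\frac{C_m}q\|\nabla v\|_2^2 .
\end{equation}
For each cell $Q$ with a parent $P$, fix $m+1$ points of $X\cap P^*$. If $Q\subset\mathcal O_\sigma$, then $P$ is not $(Y_\sigma,m-1)$-heavy, so one of these points has the label $\sigma$. This shows that
\begin{equation}\label{eq:overlap}
\sum_{\sigma=1}^q\one_{\mathcal O_\sigma}\le m+1 .
\end{equation}

\medskip\noindent{\bf Step 5. The subcritical term and conclusion.} The second term of \eqref{eq:Z} is at most $q^{-2}\ell^{-p}W$, where $W(x)=\ell(x)^p\max\{\ell_*,\dist(x,X)\}^{-p}$. On cells of side $\ell_*$ we have $W\le1$. On any other cell $Q$,
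\[
W(x)\le1+\sum_{y\in X\cap Q^*}\frac{\ell_Q^p}{|x-y|^p},
\]
and the sum has at most $m$ terms. Since $p\tau<2$, the mean of $W^\tau$ on every cell is at most $C_m$. Also $r^{2-p}/\theta(r)\le C_mq$ for $0<r\le1$, so that $q^{-2}\ell^{-p}\le C_mq^{-1}(\vartheta\Lambda+1)$. By \eqref{eq:cell},
\begin{equation}\label{eq:step5}
\int(Z_Y-Z')f^2v^2\le\frac{C_m}q\int\big(\vartheta\Lambda v^2+v^2+|\nabla v|^2\big).
\end{equation}
Combining \eqref{eq:step1}, \eqref{eq:step3}, \eqref{eq:step4a}, \eqref{eq:step4b} and \eqref{eq:step5}, we obtain \eqref{eq:one} with
\[
V=\Big(1+\frac Cm\Big)\big(\tilde w_\eps*(\vartheta n)+\vartheta n\big),\qquad
V_\sigma=V'+V'_\sigma+C_m\vartheta\Lambda\big(\one_{\mathcal O_\sigma}+q^{-1}\big).
\]
The first bound in \eqref{eq:Vbounds} follows from Young's inequality and $\|\vartheta n\|_2^2\le a\Fc/(2q)$. The second follows from the bounds on $V'$ and $V_\sigma'$, from \eqref{eq:overlap}, and from $\|\vartheta\Lambda\|_2^2\le C\Fc/q$, which is a consequence of Lemma~\ref{lem:cells}(iii).
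\end{proof}

\subsection{The many-body estimate}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\Psi$ be a normalized state in the form domain of $H$.

\medskip\noindent{\bf Step 1. A random spin basis.} Draw a unitary matrix $\mathcal U$ on $\C^q$ from the Haar measure. Then draw positions and spins $(x_j,\sigma_j)_{j\le N}$ from the density $|\mathcal U^{\otimes N}\Psi|^2$. Almost surely the positions form a labeled set $X$ of $N$ distinct points. The law of the positions, and the expectation of $H+\sum_jA_j$, do not depend on $\mathcal U$.

By Schur's lemma, the Haar average of the projection on $\operatorname{span}\{e_\sigma\otimes e_\sigma\}\subset\C^q\otimes\C^q$ equals $2/(q+1)$ times the projection on symmetric tensors. Hence, conditionally on the positions,
\begin{equation}\label{eq:haar}
\mathbb P(\sigma_i=\sigma_j)\le\frac2{q+1}\qquad(i\ne j).
\end{equation}

\medskip\noindent{\bf Step 2. Freezing the other spin states.} For fixed $\mathcal U$ and fixed spins, the wave function is antisymmetric in the positions of the $N_\sigma$ particles with spin $\sigma$. Lemma~\ref{lem:same} bounds the interaction within each of these groups. On such a wave function we get
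\begin{equation}\label{eq:H'}
H+\sum_jA_j\ge(1-C_1g)H'-CgN,
\end{equation}
where
\[
H':=\sum_j\Big(h+A-\kappa\sum_{y\in Y_{\sigma_j}}w_\eps(\cdot-y)\Big)_{x_j}.
\]
Introduce the one-body operators
\[
\hh_\sigma:=h+A-\kappa\sum_{y\in Y_\sigma}w_\eps(\cdot-y)-Z_{Y_\sigma}.
\]
The operator $\hh_\sigma$ depends only on the particles whose spin differs from $\sigma$. We fix their positions and apply the Pauli principle to the particles of spin $\sigma$. Summing over $\sigma$ and averaging gives
\begin{equation}\label{eq:pauli}
\langle H'\rangle\ge\mathbb E\Big[\sum_{j=1}^NZ_{Y_{\sigma_j}}(x_j)+\sum_{\sigma=1}^q\sum_{k=1}^{N_\sigma}\lambda_k(\hh_\sigma)\Big].
\end{equation}
Here $\langle H'\rangle$ is averaged over $\mathcal U$ and summed over spins. All potentials are bounded, because $\ell_*>0$.

\medskip\noindent{\bf Step 3. The eigenvalue sums.} Fix the labeled set $X$, and take $f$, $V$, $V_\sigma$ from Lemma~\ref{lem:one}. For $\mu\le2M$, the bound \eqref{eq:f-1} and $f\ge1$ give
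\[
\langle fu,(A-\mu)fu\rangle\ge\langle u,(A-\mu)u\rangle-\frac Cm\langle u,(h+1)u\rangle .
\]
Adding the scatterers in $X\setminus Y_\sigma$ only lowers $\hh_\sigma$. So \eqref{eq:one} implies
\[
\langle fu,(\hh_\sigma-\mu)fu\rangle\ge\Big\langle u,\Big(\hh-\mu+\frac{h+2}m-V_\sigma\Big)u\Big\rangle,\qquad \hh:=h-\frac Cm(h+1)+A-V,
\]
where $\hh$ depends on neither $\sigma$ nor $\mu$. Multiplication by $f$ is a bijection of the form domain, and $\|fu\|_2\ge\|u\|_2$. The min-max principle and \eqref{eq:LT-dual} therefore yield
\[
\Tr(\hh_\sigma-\mu)_-\le\Tr(\hh-\mu)_-+\frac m{4K}\|V_\sigma\|_2^2 .
\]
Choose $\mu=\lambda_{\lceil N/q\rceil}(\hh)$, which is at most $2M$ because $\hh\le h+A$. For this choice,
\[
\mu N-q\Tr(\hh-\mu)_-=q\inf\{\Tr(\hh\gamma):\gamma\in\Dc,\ \Tr\gamma=N/q\}.
\]
Since $\sum_{k\le N_\sigma}\lambda_k(\hh_\sigma)\ge\mu N_\sigma-\Tr(\hh_\sigma-\mu)_-$ and $\sum_\sigma N_\sigma=N$, we conclude from \eqref{eq:Vbounds} that
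\begin{equation}\label{eq:sums}
\sum_\sigma\sum_{k\le N_\sigma}\lambda_k(\hh_\sigma)\ge q\inf_{\Tr\gamma=N/q}\Tr(\hh\gamma)-C_m\Big(\frac\Fc q+\frac\Gc{q^3}\Big).
\end{equation}

\medskip\noindent{\bf Step 4. Cancellation of the classical energies.} By \eqref{eq:haar} and Lemma~\ref{lem:gain}, there is a constant $C_2$ such that the first sum in \eqref{eq:pauli} has expectation at least
\[
\mathbb E\Big[\Big(1-\frac{C_2}m\Big)\Fc+\frac{c}{q^2}\Gc\Big]-\frac{CN}q .
\]
On the other hand, \eqref{eq:Vbounds} gives, for every $\gamma$,
\[
q\int V\rho_\gamma\le q\|V\|_2\|\rho_\gamma\|_2\le\Big(1-\frac{C_2+1}m\Big)\Fc+\Big(1+\frac Cm\Big)\frac{aq}2\int\rho_\gamma^2 .
\]
Insert these two bounds and \eqref{eq:sums} into \eqref{eq:pauli}. The coefficient of $\mathbb E\Fc$ is $m^{-1}-C_mq^{-1}$, and that of $\mathbb E\Gc$ is $cq^{-2}-C_mq^{-3}$. Both are positive for large $q$, so
\[
\langle H'\rangle\ge q\inf_{\Tr\gamma=N/q}\Big\{\Big(1-\frac Cm\Big)\Tr(h\gamma)+\Tr(A\gamma)-\Big(1+\frac Cm\Big)\frac a2\int\rho_\gamma^2\Big\}-\frac CmN .
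\]
In view of \eqref{eq:H'} and $g\le a/q$, we obtain \eqref{eq:lower} by taking first $m$ and then $q$ large.
\end{proof}

\section{Collapse of the many-body energy}

\subsection{Energy upper bound}

\begin{proposition}[\textbf{Energy upper bound}]\label{prop:upper}\mbox{}\\
Let $q\to\infty$, $\eps\to0$ and $N/q\to\nu\in(0,\infty]$, where $\nu=\infty$ is allowed for $h=-\Delta$ and $h=h_1$. Then
\[
\limsup\frac{E(N,q)}N\le e_a(\nu).
\]
If $a>2K_\nu$, then $e_a(\nu)=-\infty$.
\end{proposition}

\begin{proof}
Suppose first that $\nu<\infty$. By density, it is enough to compare with finite sums $\gamma=\sum_kn_k|u_k\rangle\langle u_k|$, where the $u_k\in C_c^\infty$ are orthonormal, $0\le n_k\le1$ and $\sum_kn_k=\nu$. Adding an unoccupied orbital if necessary, choose integers $0\le N_k\le q$ with $\sum_kN_k=N$ and $N_k/q\to n_k$. Let $\Phi$ be the Slater determinant of the orbitals $u_k\otimes e_\sigma$ with $\sigma\le N_k$. Put $r=\max\{\eps,q^{-3}\}$ and
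\[
F:=1+c_r\sum_{i<j}\varphi_r(x_i-x_j)\ge1,\qquad \frac1{2c_r}:=\frac1g-\frac1{4\pi}\log\frac r\eps+\frac{\|w\|_\infty}2 .
\]
By \eqref{eq:g}, $2c_rq\to a$. Lemma~\ref{lem:phi} shows that $gF\ge2c_r$ whenever some pair satisfies $|x_i-x_j|\le\eps$. Hence
\[
-\sum_j\Delta_{x_j}F-g\sum_{i<j}w_\eps(x_i-x_j)F\le-2c_r\sum_{i<j}w_r(x_i-x_j).
\]
By \eqref{eq:gsr} and $F\ge1$,
\begin{equation}\label{eq:trial}
\langle F\Phi,HF\Phi\rangle\le\sum_j\big(\|FD_j\Phi\|^2+\|FU(x_j)^{1/2}\Phi\|^2\big)-2c_r\sum_{i<j}\langle\Phi,w_r(x_i-x_j)\Phi\rangle .
\end{equation}

We have $\|\varphi_r\|_2\le Cq^{-3}$, since $\varphi_r=0$ when $r=\eps$. In each space variable, the functions $\Phi$, $D_j\Phi$ and $U(x_j)^{1/2}\Phi$ lie in a fixed finite-dimensional space of bounded functions. If $\Xi$ is any of them, then $\|\varphi_r(x_i-x_{i'})\Xi\|\le C\|\varphi_r\|_2\|\Xi\|$ for every pair $i\ne i'$. Therefore
\[
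\|(F-1)\Xi\|\le CN^2q^{-3}\|\Xi\|=o(1)\|\Xi\| .
\]
So $\|F\Phi\|\to1$, and the first sum in \eqref{eq:trial} is $q\Tr(h\gamma)+o(q)$. In the second sum, the direct term is $\frac12q^2\int\rho_\gamma^2+o(q^2)$ because $r\to0$, and the exchange term is $O(q)$. We conclude that $E(N,q)\le q\,\Ec_a(\gamma)+o(q)$.

Now let $\nu=\infty$. Compactly supported trial states can be moved apart by translations, or by magnetic translations if $h=h_1$. Thus $E(N,q)$ is subadditive in $N$, and $E(1,q)\le2$. We split the particles into groups of $\lfloor\nu'q\rfloor$ and a remainder. The first case then gives $\limsup E(N,q)/N\le e_a(\nu')$ for every finite $\nu'$.

Finally let $a>2K_\nu$. By continuity of $K_\nu$ we may assume $\nu<\infty$. There is $\gamma\in\Dc$ of finite rank, with orbitals in $C_c^\infty$, such that $\Tr\gamma\le\nu$ and $\Tr(-\Delta\gamma)<\frac a2\int\rho_\gamma^2$. Shrink it by a factor $\lambda\to\infty$, and supply the missing trace by a fixed operator supported away from the origin. The resulting energy is at most $-c\lambda^2+O(1)$.
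\end{proof}

\subsection{Point interactions}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Let $h=-\Delta$ and $N/q\to\nu$. Suppose that $a<2K_\nu$, and choose $\eta$ with $(1+\eta)a<2(1-\eta)K_\nu$. For $A=0$ and large $q$, the infimum in \eqref{eq:lower} is non-negative. So $E(N,q)\ge-N$ for all $\eps$, and \eqref{eq:zero-range} gives
\begin{equation}\label{eq:stab}
|\ee(N,q)|\le Ne^{8\pi q/a}.
\end{equation}
If $a<2K$, the same argument proves \eqref{eq:stab} for all $N$ at once when $q\ge q_0$, because $K_{N/q}\ge K$. As $\ee(N,q)$ is non-increasing in $q$, this also shows that $S(q)$ is finite for every $q$.

Suppose next that $a>2K_\nu$. Choose $\eps=\eps_q\to0$ so small that $E(N,q)$ is within distance $1$ of its limit \eqref{eq:zero-range}. Proposition~\ref{prop:upper} gives $E(N,q)/N\to-\infty$, so the reverse of \eqref{eq:stab} holds for large $q$.

Letting $a\to2K_\nu$ from both sides proves \eqref{eq:main-nu}. The bound \eqref{eq:stab} for all $N$, together with \eqref{eq:main-nu} for $N=q^2$, proves \eqref{eq:main}.
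\end{proof}

\subsection{The rotating gas}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
Proposition~\ref{prop:upper} gives the upper bound and settles the case $a>2K_\nu$. From now on $a<2K_\nu$, so that $e_a(\nu)\ge-2$ by Lemma~\ref{lem:LT}.

\medskip\noindent{\bf Step 1. Convergence of the energy.} By Lemma~\ref{lem:LT} and the continuity of $K_\nu$, for small $\eta$ and large $q$ the infimum in \eqref{eq:lower} may be restricted to operators with
\[
\Tr(h\gamma)+\int\rho_\gamma^2\le C\Tr\gamma .
\]
The constant is independent of $\eta$ and $q$. Deleting $\eta$ from the braces in \eqref{eq:lower} thus changes the bound by at most $C\eta N$. For $\nu=\infty$ and $A=0$ this gives $\liminf E(N,q)/N\ge e_a(\infty)$.

For $\nu<\infty$, we restore the trace $\nu$ by mixing $\gamma$, with weight $o(1)$, either with $0$ or with a fixed element of $\Dc$ of finite energy and trace $\nu+1$. This changes each term by $o(1)$. Hence, for every bounded self-adjoint $A$,
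\begin{equation}\label{eq:J}
\liminf\frac1q\inf\spec\Big(H+\sum_jA_j\Big)\ge J(A):=\inf_{\gamma\in\Dc,\ \Tr\gamma=\nu}\big\{\Ec_a(\gamma)+\Tr(A\gamma)\big\}.
\end{equation}
The choice $A=0$ completes the proof of the energy limit.

\medskip\noindent{\bf Step 2. Convergence of the states.} Let $\Omega<1$, so that $h$ has compact resolvent. Along a minimizing sequence for $J(A)$, the quantity $\Tr(h\gamma)$ is bounded, and a subsequence converges in trace norm. The densities converge in $L^1$. They are bounded in $L^3$, because $\|\nabla\sqrt{\rho_\gamma}\|_2^2\le\Tr(h\gamma)$, so they converge in $L^2$. The limit is thus a minimizer. In particular the set $\mathcal M$ of minimizers for $J(0)$ is non-empty and compact.

Let $t>0$, and let $\gamma^t$ minimize $J(tA)$. Then \eqref{eq:J} and the assumption on $\Psi$ give
\[
\liminf\frac1q\Tr(A\gamma_\Psi)\ge\frac{J(tA)-J(0)}t\ge\Tr(A\gamma^t).
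\]
As $t\to0$, the $\gamma^t$ form a minimizing sequence for $J(0)$. Therefore
\begin{equation}\label{eq:FH}
\liminf\frac1q\Tr(A\gamma_\Psi)\ge\min_{\gamma\in\mathcal M}\Tr(A\gamma).
\end{equation}
With $A=-\one(h>\lambda)$, this gives $\limsup q^{-1}\Tr(\one(h>\lambda)\gamma_\Psi)\le C/\lambda$. Hence $q^{-1}\gamma_\Psi$ is relatively compact in trace norm. By \eqref{eq:FH} and the Hahn--Banach theorem, its limit points lie in the closed convex hull of $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
Let $\gamma$ be the projection on the first $k$ angular momentum states of the lowest Landau level. Then $\Tr(h\gamma)=2k$ and
\[
\pi\rho_\gamma(x)=e^{-|x|^2}\sum_{j<k}\frac{|x|^{2j}}{j!}.
\]
As $k\to\infty$, this tends to $1$ uniformly on $\{|x|^2\le(1-\delta)k\}$ for each $\delta>0$. Thus $e_a(\infty)\le2-a/(2\pi)$, and Proposition~\ref{prop:upper} gives the upper bound on the energy.

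For the lower bound, let $\gamma\in\Dc$ have finite energy, and put $\Pi^\perp=1-\Pi$ and $\Delta_\gamma=\Tr((h-2)\gamma)$. Decompose $\rho_\gamma=\rho_0+\rho_1+\rho_\times$, where $\rho_0$ and $\rho_1$ are the densities of $\Pi\gamma\Pi$ and $\Pi^\perp\gamma\Pi^\perp$. Then
\[
\rho_0\le\bar\rho:=\frac1\pi,\qquad|\rho_\times|\le2\sqrt{\rho_0\rho_1},\qquad\int\rho_\times=0 .
\]
The last identity lets us write
\[
\int\rho_\gamma(\rho_\gamma-\bar\rho)=\int\Big[-(\bar\rho-\rho_0)(\rho_0+2\rho_\times)+(2\rho_0-\bar\rho)\rho_1+(\rho_1+\rho_\times)^2\Big].
\]
We have $-(\rho_0+2\rho_\times)\le4\rho_1$ and $(\rho_1+\rho_\times)^2\le2\rho_1^2+8\rho_0\rho_1$. The right side is therefore at most $\int(9\bar\rho\rho_1+2\rho_1^2)$.

On the range of $\Pi^\perp$ we have $h\ge6$, and so $h+2\le2(h-2)$. It follows that $\int\rho_1\le\Delta_\gamma/4$ and, by Lemma~\ref{lem:LT}, that $\int\rho_1^2\le2\Delta_\gamma/K$. The bound $K\ge2\pi/1.456>4$ of \cite{FHJN} now gives
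\[
\int\rho_\gamma^2\le\frac1\pi\Tr\gamma+\Big(\frac9{4\pi}+\frac4K\Big)\Delta_\gamma\le\frac1\pi\Tr\gamma+1.72\,\Delta_\gamma .
\]
Apply Proposition~\ref{prop:lower} with $A=-\Pi^\perp/2$, for which $\Tr(A\gamma)\ge-\Delta_\gamma/8$. When $a\le1$ and $\eta$ is small, the total coefficient of $\Delta_\gamma$ is at least $1-\eta-\frac18-0.86(1+\eta)>0$. Hence, for large $q$,
\[
H-\frac12\sum_j\Pi_j^\perp\ge\Big(2-\frac a{2\pi}-4\eta\Big)N .
\]
Since $\eta$ is arbitrary, comparison with the upper bound proves both assertions.
\end{proof}

\end{document}
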